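# The metabelian and unipotent Grothendieck conjectures for curves

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Fix a prime $p$. Fields have characteristic $0$, and curves are smooth and geometrically connected. A curve $X$ has type $(g,r)$ if its compactification $\bar X$ has genus $g$ and $X$ has $r$ geometric cusps.

Let $\Delta_X$ be the maximal pro-$p$ quotient of the geometric fundamental group, and $\Delta_X^{(m)}$ its maximal $m$-step solvable quotient. Let $\Pi_X$ and $\Pi_X^{(m)}$ be the corresponding quotients of $\pi_1(X)$. Let $U_X$ be the $\mathbb Q_p$-pro-unipotent completion of $\Delta_X$, and $U_X^{(2)}$ its metabelian quotient. A field is *sub-$p$-adic* if it embeds in a finitely generated extension of $\mathbb Q_p$.

The $m$-step solvable Grothendieck conjecture predicts that a hyperbolic curve over a finitely generated field is determined by its geometrically $m$-step solvable fundamental group for every $m\ge2$ [Y2]. The previous results are as follows.

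- Mochizuki [Mo, Theorem A′] proved a Hom-form with $m=5$ over sub-$p$-adic fields.
- Yamaguchi [Y2] reached $m=4$ for most curves with $r\geq3$.
- In genus $0$, after Nakamura [Na], Yamaguchi reached $m=3$ [Y1] and then $m=2$ [Y3].

Yamaguchi's results also cover positive characteristic, which is not treated here. The text of the very recent preprint [MG] was not available to me, and it may overlap with the metabelian statements below.

**Theorem A.** *Let $K$ be sub-$p$-adic, $X$ a curve over $K$, and $Y$ a hyperbolic curve over $K$ of type $(g,r)$ with $r\ne1$. Let $\alpha:\Pi_X\to\Pi_Y^{(2)}$ be an open homomorphism over $G_K$.*

1. *There is a unique dominant $K$-morphism $f:X\to Y$ inducing the same map $\Delta_X^{(1)}\to\Delta_Y^{(1)}$ as $\alpha$. If $\alpha$ induces $\Pi_X^{(2)}\cong\Pi_Y^{(2)}$, then $f$ is an isomorphism.*
2. *If $X$ is proper or $g=0$, then $\alpha$ is $\Delta_Y^{(2)}$-conjugate to $f_*$.*

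The second theorem dispenses with finite covers altogether. The group $U_X$ has no finite quotients and carries no distinguished lattice. It amounts to a pro-nilpotent Lie algebra over $\mathbb Q_p$ with an outer Galois action.

**Theorem B.** *Let $k$ be finitely generated over $\mathbb Q$, and let $X,Y$ be proper curves of genus at least $2$ over $k$. Then $f\mapsto f_*$ is a bijection*
$$\{\text{nonconstant $k$-morphisms }X\to Y\}\xrightarrow{\ \sim\ }\big(\{\text{surjections }U_X\to U_Y\}/\text{conjugacy}\big)^{G_k}.$$
*The same holds with $U_Y^{(2)}$ in place of $U_Y$.*

A motivic form of the Hom conjecture, using all realizations, is proposed in [Ra]. Theorem B uses a single rational realization. By contrast, the Hodge-theoretic theorem of Hain and Pulte [Pu] uses the integral structure.

The third theorem settles the weak form of the $m$-step solvable conjecture in characteristic $0$.

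**Theorem C.** *Let $X,Y$ be hyperbolic curves over a finitely generated field $k$, with $\Pi_X^{(m)}\cong\Pi_Y^{(m)}$ over $G_k$ and $m\ge2$. Then $X\cong Y$, unless $m=2$ and both curves have type $(1,1)$. In that case the conclusion can fail, even for the profinite metabelian quotients.*

The proof of Theorem A follows Mochizuki's idea of finding points of degree prime to $p$ on twisted covers and comparing differential forms. We implement it using only abelian covers, by means of Fontaine's integration and Lichtenbaum's period–index theorem (compare [St]). For Theorem B, a map of unipotent groups gives a formal map of Alexander modules at the trivial character. We show that Galois equivariance forces this map to be integral up to isogeny.

## 2. Preliminaries

Let $Y$ be hyperbolic. Put
$$A=A_Y=\Delta_Y^{(1)}\cong\mathbb Z_p^d,\qquad V=A[1/p],\qquad \Lambda=\mathbb Z_p[[A]],\qquad M=\ker(\Delta_Y^{(2)}\to A).$$
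Write $[a]\in\Lambda$ for the element given by $a\in A$, and $I$ for the augmentation ideal. Let $\varepsilon_Y\in H^2(\Pi_Y^{(1)},M)$ be the class of the extension $\Pi_Y^{(2)}$.

By Fox calculus, $M$ is the middle homology of
$$\Lambda\longrightarrow\Lambda^d\longrightarrow\Lambda, \tag{2.1}$$
where the first term is omitted if $Y$ is affine. For standard generators $a_i$, the second map is $e_i\mapsto T_i=[a_i]-1$, and the first is $1\mapsto\sum_{i\le g}(T_ie_{g+i}-T_{g+i}e_i)$. The module $M$ is generated by the commutators $T_ie_j-T_je_i$. We use four consequences.

**(M1)** Away from $V(I)$, the module $M$ is locally free, with fibre $H_1(Y_{\bar K},\chi)$ at a character $\chi\neq1$. Moreover $M$ is reflexive. Indeed, the kernel of the second map is reflexive. In the proper case $d\geq4$, so its quotient by $\Lambda$ still has depth at least $2$ along $V(I)$.

**(M2)** Open subgroups of $\Delta_Y^{(2)}$ have trivial centralizer, since $M$ is a nonzero torsion-free $\Lambda$-module.

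**(M3)** Suppose $Y$ is proper and $B\cong\mathbb Z_p^n$ maps to $A$ with open image. Then $H^0(B,M)=H^1(B,M)=0$ and $H^2(B,M)\cong\mathbb Z_p$. This follows by dimension shifting, since $H^i(B,\Lambda)=0$ for $i<d$.

**(M4)** The commutator subgroup of $U_Y^{(2)}$ is the $I$-adic completion $\widehat M$ of $M[1/p]$. It is torsion-free, so $U_Y^{(2)}$ is centre-free. Recall that $\operatorname{Lie}U_Y$ is centre-free and is isomorphic to its completed associated graded for the lower central series $\Gamma^\bullet$. Hence the graded Lie algebras of both $U_Y$ and $U_Y^{(2)}$ are centre-free.

For any curve $Z$ with cusp divisor $D$, let $J_Z$ be the generalized Jacobian. Its Tate module is $A_Z$, and its space of invariant forms is $W_Z=H^0(\bar Z,\Omega^1(D))$. If $Y$ is hyperbolic with $r\neq1$, then $Y$ embeds geometrically as a closed curve in $J_Y$. In this case $W_Y$ is base-point free of dimension at least $2$, so it defines a finite morphism $\operatorname{can}$ from $\bar Y$ to projective space.

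**Lemma 2.1.** *Let $Y$ be hyperbolic with $r\ne1$.*

1. *A dominant $f:X\to Y$ is determined by its action on $W_Y$, and hence by $f_*:V_X\to V_Y$.*
2. *If a $G_K$-equivariant map $a:V_X\to V_Y$ is induced by a dominant morphism over an extension of $K$, that morphism is defined over $K$.*
3. *Let $K$ be the function field of a variety $S$ over which $X$, $Y$, their compactifications and $a$ spread out. If $a$ is induced by a dominant morphism at every closed point of $S$, then it is so induced over $K$.*

*Proof.* Two maps with the same action on $W_Y$ differ by a translation of $J_Y$ preserving $Y$. This is an automorphism of $Y$ of finite order acting trivially on homology. Its Lefschetz number is $2-2g-r\neq0$, so it has a fixed point and the translation is zero. This proves (1), and (2) follows by descent.

For (3), degrees are bounded by Riemann–Hurwitz, so the dominant morphisms are parametrized by an $S$-scheme of finite type. Those inducing $a$ form an open and closed subscheme. Its image is constructible and contains every closed point, so it contains the generic point. ∎

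**Lemma 2.2.** *Let $K/\mathbb Q_p$ be finite. Suppose $X,Y$ are proper, or $Y$ has genus $0$. Let $U$ be $U_Y$ or $U_Y^{(2)}$. If two surjections $\varphi,\varphi':U_X\to U$ have $G_K$-invariant conjugacy classes and agree on abelianizations, they are conjugate.*

*Proof.* Suppose they agree modulo $\Gamma^n$, with $n\ge2$. Their difference gives $b\in\operatorname{Hom}(V_X,\operatorname{gr}^nU)$.

For $\sigma\in G_K$, the conjugating elements expressing the invariance of $\varphi$ and of $\varphi'$ agree modulo $\Gamma^{n-1}$, by (M4). Hence the class of $b$ in
$$\operatorname{Hom}(V_X,\operatorname{gr}^nU)/\operatorname{ad}(\operatorname{gr}^{n-1}U)$$
is Galois invariant.

This representation has no invariants. In genus $0$ its Hodge–Tate weights are among $n-1$ and $n$. In the proper case its Weil–Deligne representation is pure of weight $1-n<0$ in the weight–monodromy sense (see [BL]). The monodromy operator is therefore injective on Frobenius-fixed vectors.

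So conjugation by an element of $\Gamma^{n-1}$ gives agreement modulo $\Gamma^{n+1}$. Pass to the limit. ∎

## 3. Fontaine's integration

In §§3–4, $K/\mathbb Q_p$ is finite, $C$ is the completion of $\bar K$, and $\Omega=\Omega^1_{\mathcal O_{\bar K}/\mathcal O_K}$. We use the following results of Fontaine [Fo] and Tate [Ta].

- We have $\Omega\cong(\bar K/\mathfrak a)(1)$ for a principal fractional ideal $\mathfrak a$, so $V_p\Omega\cong C(1)$.
- If $\mathcal O_L=\mathcal O_K[\pi]$, the annihilator of $d\pi\in\Omega$ is generated by the different of $L/K$.
- For finite $L/K$ and $j\neq0$, we have $H^0(L,C(j))=H^1(L,C(j))=0$.

In particular $H^1(L,T_p\Omega)=\Omega^{G_L}$.

**Lemma 3.1.** *Given finite $L/K$ and $c\ge0$, a single power of $p$ kills $\Omega^{G_{L'}}$ for all finite $L'/L$ with $v_p([L':L])\le c$.*

*Proof.* Let $\chi$ be the cyclotomic character. An invariant element not killed by $p^m$ gives $b\in\bar K^\times$ with $\chi(\sigma)\sigma(b)/b\equiv1\pmod{p^m}$ for $\sigma\in G_{L'}$.

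Multiply the conjugates of $b$ under representatives of $G_L/G_{L'}$. This gives the same congruence on $G_L$, with $\chi^{[L':L]}$ in place of $\chi$. A suitable power $b'$ of the product therefore satisfies
$$|\chi(\sigma)^j\sigma(b')-b'|\le|p^m|\,|b'|\qquad(\sigma\in G_L),\qquad j=(p-1)p^c.$$
By Tate's theorem, the coboundary map $C(j)\to Z^1(G_L,C(j))$ is a continuous bijection of Banach spaces. Its inverse is bounded, and this bounds $m$. ∎

We need Fontaine's construction for logarithmic forms. The rule $\ell(b)=(p/b)\,db$, for $|p|\le|b|\le1$, extends by taking roots to a homomorphism $\ell:\bar K^\times\to\Omega$. It satisfies $b\,\ell(b)=p\,db$ for integral $b$.

For a set $S$, put $\mathcal F(S)=\operatorname{Map}(S,\Omega)[1/p]$. Thus two functions are identified when their difference is killed by a single power of $p$. This is a module over the bounded $\bar K$-valued functions on $S$.

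Let $\bar Z$ be smooth and proper, $D$ a strict normal crossings divisor, and $Z=\bar Z-D$. Let $Z_0\subset\bar Z$ be an affine open on which the components of $D$ are principal. Let $S\subset (Z\cap Z_0)(\bar K)$ be bounded in $Z_0$.

Then $(d,p^{-1}\ell)$ is a logarithmic $K$-derivation of $\mathcal O(Z_0)$ into $\mathcal F(S)$. It induces an $\mathcal O(Z_0)$-linear map
$$\Omega^1_{Z_0}(\log D)\to\mathcal F(S),\qquad \omega\mapsto(z\mapsto z^*\omega).$$
By the universal property, these maps agree on overlaps and are functorial for morphisms of pairs. Finitely many such $S$ cover $Z(\bar K)$. So every global logarithmic form defines an element of $\mathcal F(Z(\bar K))$.

Apply this to an invariant form $\omega$ on an extension $J$ of an abelian variety by a split torus. The group law extends to suitable compactifications. Hence $P\mapsto P^*\omega$ is additive up to an error killed by a single power of $p$.

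After multiplying $\omega$ by a power of $p$, this function is represented by a homomorphism $h_\omega:J(\bar K)\to\Omega$. The homomorphism is unique because $J(\bar K)$ is divisible, and so it is $G_K$-equivariant.

**Lemma 3.2.** *The map $\omega\mapsto T_ph_\omega$ gives an isomorphism from the invariant forms on $J$ to $\operatorname{Hom}_{G_K}(T_pJ,C(1))$. The induced map $H^1(L,T_pJ)\to\Omega^{G_L}$ sends the Kummer class $\kappa(P)$ to $h_\omega(P)$.*

*Proof.* The first statement is proved in [Fo] for abelian varieties and for $\mathbb G_m$. It follows for extensions by the five lemma. The second statement is naturality of connecting maps. ∎

## 4. The local theorem

**Proposition 4.1.** *Let $Y/K$ be hyperbolic with $r\ne1$, and let $\alpha:\Pi_X\to\Pi_Y^{(1)}$ be an open homomorphism over $G_K$. Suppose $p^c\alpha^*\varepsilon_Y=0$ in $H^2(\Pi_X,M_Y)$ for some $c$. Then $\alpha$ is $A_Y$-conjugate to $f_*$ for a dominant $f:X\to Y$.*

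Write $A,V,M$ for the objects attached to $Y$, and $s_z$ for the Galois section of a point $z$. The difference of two sections of $\Pi_Y^{(1)}$ over $L$ is a class in $H^1(L,A)$. For points of $Y$ we have $s_y-s_{y'}=\kappa(y-y')$.

The torsion of $J_Y(L)$ is finite, so $A^{G_L}=0$. Hence restriction to a finite extension is injective on $H^1(L,A)$. By this and Lemma 2.1 we may enlarge $K$. We assume that both curves have rational points and rational cusps.

### 4.1. Approximate points

**Lemma 4.2.** *For $x\in X(L)$ and $n\ge1$, there are a finite extension $L'/L$ and a point $y\in Y(L')$ with*
$$v_p([L':L])\le c+1,\qquad s_y-\alpha s_x\in p^nH^1(L',A).$$

*Proof.* Let $Y_n/L$ be the cover defined by the subgroup $\alpha s_x(G_L)\cdot p^nA$. Let $X_n/L$ be the cover defined by its inverse image under $\alpha$. The point $x$ lifts to $X_n(L)$. It suffices to find a point of $Y_n$ over a field $L'$ as in the statement.

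By hypothesis, $\alpha$ lifts to a homomorphism $\tilde\alpha$ into the pushout of $\Pi_Y^{(2)}$ along $M\subset p^{-c}M$. Let $\Delta_n\subset\Delta_Y^{(2)}$ be the inverse image of $p^nA$. Let $\mathfrak u$ be the $\mathbb Q_p$-Lie algebra of $\Delta_n/\Gamma^3\Delta_n$, so that
$$0\to\mathfrak z\to\mathfrak u\to H\to0,\qquad \mathfrak z=[\mathfrak u,\mathfrak u],\quad H=H_1(Y_{n,\bar K},\mathbb Q_p).$$
The map $M\to\exp\mathfrak u$ extends uniquely to $p^{-c}M$. So $\tilde\alpha$ induces a map $\operatorname{Lie}U_{X_n}\to\mathfrak u$. Its image $H'$ in $H$ surjects onto $V$.

*Step 1: the map $\operatorname{ad}:H\to\operatorname{Hom}(H',\mathfrak z)$ is injective.* An element of the kernel has image in $V$ commuting with all of $V$ in $\operatorname{gr}U_Y$. That image is therefore zero. So the element lies in the sum of the nontrivial isotypic parts of $H$ under $A/p^nA$.

Put $I_n=\ker(\Lambda\to\mathbb Z_p[A/p^nA])$. The group $\Gamma^2\Delta_n/I_nM$ is a quotient of $\bigwedge^2(p^nA)$, on which $A$ acts trivially. Hence, at a character $\chi\ne1$, the spaces $H$ and $\mathfrak z$ agree with $M/I_nM$ and $I_nM/I_n^2M$.

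By (M1), $\mathfrak z_\chi=V\otimes H_\chi$. The bracket of $h\in H$ with $m\in H_\chi$ is $\bar h\otimes m$, where $\bar h$ is the image of $h$ in $V$. Injectivity follows.

*Step 2: a de Rham condition.* Choose a finite Galois extension $F/L$ and a point $y_1\in Y_n(F)$. Let $\xi\in H^1(F,H)$ be the difference of the sections $\tilde\alpha s_x$ and $s_{y_1}$. These sections give two Galois actions on $\mathfrak u$. Their extension classes in $H^1(F,\operatorname{Hom}(H,\mathfrak z))$ differ by $\operatorname{ad}\xi$.

The Lie algebra of the unipotent fundamental group at a rational point is pro-de Rham [Be]. So $\mathfrak u$ is de Rham for the action of $s_{y_1}$. For the action of $\tilde\alpha s_x$, the inverse image of $H'$ is the sum of $\mathfrak z$ and the image of $\operatorname{Lie}U_{X_n}$. It is therefore de Rham as well.

Thus $\operatorname{ad}\xi$ vanishes in $H^1(F,\operatorname{Hom}(H',\mathfrak z)\otimes B_{\rm dR})$. An injection of de Rham representations splits equivariantly after tensoring with $B_{\rm dR}$. By Step 1, $\xi\in H^1_g(F,H)$.

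*Step 3: period and index.* Let $J$ be the Jacobian of $\bar Y_n$, and put $P=\operatorname{Pic}^{p^c}_{\bar Y_n}$. The geometrically pro-$p$ fundamental group of $P$ is the pushout of $\Pi^{(1)}_{\bar Y_n}$ along multiplication by $p^c$. So $\tilde\alpha s_x$ gives a section of it over $L$.

By [BK, Example 3.11], $H^1_g(F,V_pJ)$ is spanned by the Kummer image. The cokernel of $J(F)\to H^1(F,T_pJ)$ is torsion-free. By Step 2, our section therefore comes over $F$ from a point $Q\in P(F)$.

For $\tau\in\operatorname{Gal}(F/L)$, the point $\tau Q-Q$ has trivial Kummer class, so it is torsion of order prime to $p$. Hence the class of $P$ in $H^1(L,J)$ has order prime to $p$. Thus the period of $\bar Y_n$ has $p$-adic valuation at most $c$.

The index of a proper curve over a $p$-adic field divides twice its period [Li]. So $\bar Y_n(L')\neq\emptyset$ for some $L'$ with $v_p([L':L])\le c+1$. By the implicit function theorem we can move the point off the cusps. ∎

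### 4.2. Proof of Proposition 4.1

By Lemma 3.2, there is a linear map $\alpha^*:W_Y\to W_X$ with $T_ph_{\alpha^*\omega}=T_ph_\omega\circ\alpha$. It is injective because $\alpha$ is open.

Fix a basis $\omega_i$ of $W_Y$ and a nonconstant $t\in K(X)$, and write $\alpha^*\omega_i=g_i\,dt$. The rational map $\psi=[g_1:g_2:\cdots]$ is nonconstant.

Call $x\in X(\bar K)$ *good* if $t$ is regular and étale at $x$, the $g_i(x)$ are not all zero, and $\operatorname{can}^{-1}(\psi(x))$ contains no cusp. All but finitely many points are good.

*Step 1: for good $x$, some $y\in\operatorname{can}^{-1}(\psi(x))$ satisfies $s_y=\alpha s_x$.*

Choose a finite $K_1/K$ over which $x$ and the points of this fibre are rational. The finitely many classes $\xi_y=s_y-\alpha s_x$ define affine actions of $G_{K_1}$ on $A$. These factor through a $p$-adic Lie group $\mathcal G=\operatorname{Gal}(F/K_1)$.

Enlarge $K_1$ until $[K_1:\mathbb Q_p]>\dim\mathcal G$. By local class field theory there is then a ramified $\mathbb Z_p$-extension of $K_1$ not contained in $F$. Its intersection with $F$ is finite over $K_1$. Choose layers $L_j$ whose different over $K$ is divisible by $p^{2j}$, and write $\mathcal O_{L_j}=\mathcal O_K[\pi_j]$.

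For large $j$ there are points $x_j\in X(L_j)$ with
$$t(x_j)=t(x)+p^j\pi_j,\qquad x_j\to x .$$
The order of $p^jd\pi_j$ tends to infinity. So, for a bounded sequence $b_j$,
$$(b_j\cdot x_j^*dt)_j=0\text{ in }\mathcal F(\mathbb N)\quad\Longrightarrow\quad b_j\to0. \tag{4.1}$$

By Lemmas 3.1 and 4.2, there are $n_j\ge j$ and $y_j\in Y(L_j')$ with $v_p([L'_j:L_j])\le c+1$ and
$$s_{y_j}-\alpha s_{x_j}\in p^{n_j}H^1(L_j',A),\qquad p^{n_j}\Omega^{G_{L'_j}}=0 .$$
Apply Lemma 3.2. The base points contribute a fixed element of $\Omega$, which is zero in $\mathcal F(\mathbb N)$. We obtain
$$(y_j^*\omega)_j=(x_j^*\alpha^*\omega)_j\quad\text{in }\mathcal F(\mathbb N)\qquad(\omega\in W_Y). \tag{4.2}$$

After passing to a subsequence and renumbering, the $y_j$ lie in a bounded subset of an affine open of $\bar Y$ on which $\omega_1$ generates the logarithmic forms. Write $\omega_i=u_i\omega_1$ there. By (4.1) and (4.2),
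$$g_i(x_j)-u_i(y_j)g_1(x_j)\to0 .$$
It follows that $g_1(x)\neq0$ and $\operatorname{can}(y_j)\to\psi(x)$. Since $\operatorname{can}$ is finite, a subsequence of the $y_j$ converges to some $y\in\operatorname{can}^{-1}(\psi(x))$.

By the exponential map, a point of a semiabelian variety that is close to $0$ is divisible by a high power of $p$ over its own field of definition. Apply this to $x_j-x$ and $y_j-y$. We find that $\xi_y|_{L_j'}$ is divisible by $p^{m_j}$, where $m_j\to\infty$.

The images of the $G_{L'_j}$ in $\mathcal G$ have indices with bounded $p$-part. The group $\mathcal G$ has a finitely generated open normal pro-$p$ subgroup. So these images contain a common open subgroup $\mathcal G_0$.

The affine action of $\mathcal G_0$ defined by $\xi_y$ has a fixed point modulo every power of $p$. By compactness it has a fixed point. Since restriction is injective, $\xi_y=0$.

*Step 2: construction of $f$.* By Step 1, $\psi$ maps into the curve $Y_0=\operatorname{can}(\bar Y)$. Choose a dense open $X^\circ$ of good points over which $X'=X^\circ\times_{Y_0}Y$ is finite étale.

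Take $x\in X^\circ(\bar K)$, with $x_j$ as above. Step 1, applied to each $x_j$, gives new points $y_j$ with $(x_j,y_j)\in X'$ and $s_{y_j}=\alpha s_{x_j}$. A subsequence converges to a point $x'=(x,y)$. By étaleness, its terms are eventually rational over $L_j$.

The last part of Step 1 again gives $s_y=\alpha s_x$. Equation (4.2) also holds for the new points. By (4.1), all the forms
$$\eta_\omega=\mathrm{pr}_2^*\omega-\mathrm{pr}_1^*\alpha^*\omega\qquad(\omega\in W_Y)$$
vanish at $x'$.

Since $x$ was arbitrary, the $\eta_\omega$ vanish identically on some geometric component of $X'$. Apply Lemma 2.1(1) on a Galois cover splitting $X'$. It shows that this component is unique and has degree one over $X^\circ$. So it is the graph of a dominant $K$-morphism $f:X^\circ\to Y$.

On the other components the $\eta_\omega$ have only finitely many common zeros. After shrinking $X^\circ$, we thus have $\alpha s_x=s_{f(x)}$ for all $x\in X^\circ(\bar K)$.

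*Step 3: $f$ induces $\alpha$.* Put $\delta=\alpha-f_*:A_{X^\circ}\to A$. Differences of points generate $J_{X^\circ}(\bar K)$, so $\delta_*\kappa(P)=0$ for every $P$.

Take $P$ in the $p$-power torsion $V_{X^\circ}/A_{X^\circ}$. The connecting map $(V/A)^{G_L}\to H^1(L,A)$ is injective, so $\delta(P)=0$ in $V/A$. Hence $\delta=0$.

The difference of $\alpha$ and $f_*$ is now a class in $H^1(K,A)$. It vanishes at a point, so it is zero.

Finally, extend $f$ to $X\to\bar Y$. If $r\ge2$, cuspidal inertia groups inject into $A$, whereas $\alpha$ kills inertia at the points of $X-X^\circ$. Hence $f(X)\subset Y$. ∎

## 5. Proof of Theorem A

Embed $K$ in a finitely generated extension $K'$ of $\mathbb Q_p$ over which both curves have points. Spread out the pointed curves over a smooth variety $S$ with function field $K'$. The Galois actions on $\Delta_X$ and $\Delta_Y$ factor through $\pi_1(S)$.

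By (M2), the base change of $\alpha$ descends to
$$\Delta_X\rtimes\pi_1(S)\to\Delta_Y^{(2)}\rtimes\pi_1(S).$$
It therefore specializes at every closed point of $S$. Proposition 4.1 with $c=0$, together with Lemma 2.1, gives the unique $f$.

Suppose $\alpha$ induces an isomorphism. The ranks of $\operatorname{gr}^1$ and $\operatorname{gr}^2$ show that $X$ and $Y$ have the same Euler characteristic. By Riemann–Hurwitz, $f$ is an isomorphism. This proves (1).

For (2), work at one closed point of $S$. By Lemma 2.2, $\alpha$ and $f_*$ differ on $\Delta_X$ by conjugation by some $u\in U_Y^{(2)}(\mathbb Q_p)$. Since $U_Y^{(2)}$ is centre-free, $u$ also conjugates the two maps on the arithmetic group.

These maps are $A$-conjugate in $\Pi_Y^{(1)}$, and $V$ has no Galois invariants. So the image of $u$ in $V$ lies in $A$, and we may assume $u\in\widehat M$.

Then $([a]-1)u\in M$ for all $a$ in an open subgroup of $A$. Two of these elements $[a]-1$ are coprime in $\Lambda$, so reflexivity gives $u\in M$. By (M2), conjugacy on $\Delta_X$ implies conjugacy on the original group $\Pi_X$. ∎

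## 6. Proof of Theorem B

Injectivity is Lemma 2.1. Let $\varphi:U_X\to U_Y^{(2)}$ be a surjection with invariant conjugacy class, inducing $a:V_X\to V=V_Y$. By Lemma 2.2, applied after specializing and completing, it suffices to show that $a$ comes from a morphism. This covers the target $U_Y$ as well. By Lemma 2.1 we may assume that $k$ is a number field, and we may enlarge it.

We use two theorems about an abelian variety over $k$. Its rational Tate module is semisimple [Fa]. Its Galois image contains an open subgroup of the homotheties $\mathbb Z_p^\times$ [Bo].

### 6.1. Setup

Choose rational base points. By (M4), there are unique elements $\tilde c_\sigma$ with $\varphi\sigma=\operatorname{conj}(\tilde c_\sigma)\sigma\varphi$. Their images $c_\sigma\in V$ form a continuous cocycle.

Choose a Galois-stable lattice $A\subset V$ containing $A_Y$, $a(A_X)$ and all the $c_\sigma$. In this section put $d=2g(Y)$, $\Lambda=\mathbb Z_p[[A]]$ and $R=\Lambda[1/p]$. Let $\widehat R$ be the completion of $R$ at the trivial character. Put
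$$P=M_X\otimes_{\Lambda_X}R,\qquad Q=M_Y\otimes_{\Lambda_Y}R,$$
and let $\sigma$ act on $Q$ by $[c_\sigma]\sigma$. Restricting $\varphi$ to commutator subgroups gives a surjective, $G_k$-invariant element
$$u\in\operatorname{Hom}_R(P,Q)\otimes\widehat R.$$

The group $G_\infty=\ker(G_k\to\operatorname{GL}(A))$ acts $R$-linearly. Put $N=\operatorname{Hom}_{R,G_\infty}(P,Q)$. Since $\operatorname{Hom}_R(P,Q)$ is torsion-free, finitely many elements of $G_\infty$ suffice to cut out $N$. By flatness, $u\in N\otimes\widehat R$. In particular $N\ne0$.

Let $\Sigma$ be the finite set of characters of $A$ that are trivial on $A_Y$ or on $a(A_X)$. Outside $\Sigma$, the modules $P$ and $Q$ are locally free.

Let $\chi\notin\Sigma$ be a torsion character. Up to finite twists, the fibres $P_\chi$ and $Q_\chi$ are summands of Tate modules of Jacobians of covers. So we have:

**(S)** $P_\chi\oplus Q_\chi$ is semisimple under the stabilizer of $\chi$, and hence under its normal subgroup $G_\infty$.

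**(H)** For every $z\in\mathbb Z_p^\times$ close enough to $1$, some $\sigma\in G_k$ fixing $\chi$ acts as $z$ on each of $V_X,V,P_\chi,Q_\chi$.

Blow up the trivial character in $\operatorname{Spec}R$ and delete the rest of $\Sigma$. Let $E\cong\mathbb P^{d-1}$ be the exceptional divisor. For each of $X$ and $Y$, the complex (2.1) gives a complex
$$\mathcal O(E)\hookrightarrow\mathcal O^{2g}\twoheadrightarrow\mathcal O(-E),$$
where $g$ is the genus of that curve and the first map is a subbundle. The cohomology bundles $\mathcal P$ and $\mathcal Q$ extend $P$ and $Q$.

The generators $T_ie_j-T_je_i$ show that $\mathcal P(-E)$ and $\mathcal Q(-E)$ are the pullbacks of $P$ and $Q$ modulo torsion. So $G_k$ acts on $\mathcal W=\mathcal P\oplus\mathcal Q$. An element acting on $V_X$ as a scalar $z$ acts as $z^2$ on $\mathcal W(-E)|_E$ and as $z$ on $\mathcal O(-E)|_E$. It therefore acts as $z$ on $\mathcal W|_E$.

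The bundle $\mathcal Q|_E$ is the null-correlation bundle, which is geometrically indecomposable [OSS, I.4.2]. On a line, the cohomology of such a complex $\mathcal O(-1)\to\mathcal O^{2g}\to\mathcal O(1)$ is either trivial or of the form
$$\mathcal O(1)\oplus\mathcal O^{2g-4}\oplus\mathcal O(-1). \tag{6.1}$$
For $\mathcal Q|_E$, the second case occurs exactly on the lines that are isotropic for the symplectic form.

### 6.2. The commutant of $G_\infty$

Let $\mathcal B\subset\mathcal End(\mathcal W)$ be the subsheaf of endomorphisms commuting with $G_\infty$. It is saturated.

**Lemma 6.1.** *Along $E$, and at every torsion character outside $\Sigma$, the sheaf $\mathcal B$ is a subbundle on which the trace form is nondegenerate.*

*Proof.* Torsion characters are Zariski dense. By (S), a nilpotent ideal of the algebra generated by $G_\infty$ vanishes at all those outside $\Sigma$, so it is zero. Thus $G_\infty$ acts semisimply on the generic fibre, and the trace form on $\mathcal B$ is generically nondegenerate.

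Let $e$ be the rank of $\mathcal B$. Since $R$ is factorial, the saturation of $\bigwedge^e\mathcal B$ in $\bigwedge^e\mathcal End(\mathcal W)$ has a generator $\beta$ over $\operatorname{Spec}R-\Sigma$. This section vanishes only in codimension at least $2$.

Let $h=\langle\beta,\beta\rangle\in R-\{0\}$ be its square under the trace form. There are units $\rho_\sigma\in R^\times$ with
$$\sigma\beta=\rho_\sigma\beta,\qquad\sigma h=\rho_\sigma^2h .$$
We claim that $h$ vanishes at no torsion character.

First suppose $\chi\notin\Sigma$ and $\beta(\chi)\ne0$. Take $\sigma$ as in (H), with $z$ of infinite order. Then $\rho_\sigma(\chi)=1$. If $h$ has order $j$ at $\chi$, its leading term is multiplied by $z^j$. Hence $j=0$.

Now suppose $h(\chi_0)=0$ for some torsion character $\chi_0$. The ideal $(h)$ is stable under a homothety of infinite order fixing $\chi_0$. So in logarithmic coordinates at $\chi_0$ it is homogeneous, and is generated by the leading form of $h$.

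Choose a zero $v\in\operatorname{Hom}(A,\mathbb C_p)$ of that form whose coordinates have transcendence degree $d-1$ over $\mathbb Q_p$. Then $\ker v$ has rank at most one.

View $h$ as a bounded measure $\mu$ on $A$. It vanishes on the formal curve $s\mapsto\chi_0\exp(sv)$, so $\int\chi_0v^j\,d\mu=0$ for all $j$. By the $p$-adic Stone–Weierstrass theorem, the pushforward of $\chi_0\mu$ to $A/\ker v$ is zero. As $h\neq0$, the kernel has rank exactly one.

Thus $h(\chi_0\chi)=0$ for every torsion character $\chi$ of $A/\ker v$. These points are dense in a divisor. One of them therefore lies outside $\Sigma$ and outside the zeros of $\beta$, contradicting the first case. This proves the claim.

Finally, let $m\in\mathbb Z$ be the order of $\beta$ along $E$. If $\sigma$ acts on $V_X$ as a homothety $z$ of infinite order, then $\rho_\sigma(1)=z^m$. Since $h(1)\ne0$, we have $\rho_\sigma(1)^2=1$, so $m=0$.

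At all the points in question, $\beta$ is therefore regular and $\langle\beta,\beta\rangle$ is a unit. The lemma follows. ∎

**Lemma 6.2.** *The group $G_\infty$ does not act on $M_Y$ by scalars.*

*Proof.* Suppose that each $\sigma\in G_\infty$ acts by a scalar $\theta_\sigma$. Then $\theta_\sigma\in\Lambda_Y^\times$, since $\Lambda_Y$ is normal. The action on $\operatorname{gr}^2$ gives $\theta_\sigma(1)=1$.

Put $g=g(Y)$. For torsion $\chi\ne1$, the space $H_1(Y,\chi)$ has Hodge numbers $(g-1,g-1)$ at every embedding. So its determinant, divided by the $(g-1)$-st power of the cyclotomic character, has all Hodge–Tate weights zero. Such a character is finitely ramified at $p$, and hence has finite order by class field theory. The cyclotomic character is trivial on $G_\infty$. Thus every $\theta_\sigma(\chi)$ is a root of unity, necessarily of $p$-power order.

We now use Higman's argument. By Fourier inversion, the coefficients of $\theta_\sigma$ in $\mathbb Z_p[A_Y/p^n]$ lie in $\mathbb Z[1/p,\mu_{p^\infty}]\cap\mathbb Z_p=\mathbb Z$. By Parseval, their squares sum to $1$. Hence $\theta_\sigma\in[A_Y]$.

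Since $H^1(A_Y,M_Y)=0$, it follows that $G_\infty$ acts on $\Delta_Y^{(2)}$ by inner automorphisms. An element of $G_k$ acting as a homothety of infinite order then centralizes the outer Galois action. By (M2), its action extends to an automorphism of $\Pi_Y^{(2)}$ over $G_k$. Theorem A gives an automorphism of $Y$ of infinite order, which is impossible. ∎

**Lemma 6.3.** *The module $N$ is free of rank one.*

*Proof.* Work on $E$ over $\bar{\mathbb Q}_p$. By Lemma 6.1, $\mathcal B|_E$ is a bundle of semisimple algebras. Projective space is simply connected and has trivial Brauer group. So Morita theory gives vector bundles $S_i,F_i',F_i''$ with
$$\mathcal B|_E=\prod_i\mathcal End(F_i'\oplus F_i''),\qquad \mathcal P|_E=\bigoplus_i S_i\otimes F_i',\qquad\mathcal Q|_E=\bigoplus_i S_i\otimes F_i''.$$
By indecomposability we may assume $\mathcal Q|_E=S_1\otimes F_1''$. Then $N$ has rank $\operatorname{rk}F_1'\cdot\operatorname{rk}F_1''$.

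Since $\mathcal Q|_E$ is trivial on a general line, we can twist so that $S_1$ and $F_1''$ have degree zero. On an isotropic line, one of them is nontrivial. It then has summands of both positive and negative degree. If its tensor product with a bundle $F$ is a direct summand of a bundle of the form (6.1), or of a trivial bundle, then $F$ has rank at most one.

If $F''_1$ is nontrivial on that line, then $S_1$ has rank one. In that case $G_\infty$ commutes with every endomorphism of $Q$, contrary to Lemma 6.2.

So $S_1$ is nontrivial on that line, and $F_1'$ and $F_1''$ have rank at most one. Since $N$ is nonzero and reflexive, and $R$ is factorial, $N$ is free of rank one. ∎

### 6.3. Integrality

Write $u=F\nu$, where $\nu$ generates $N$ and $F\in\widehat R$. Since $u$ is surjective, $F$ is a unit. We normalize so that $F(1)=1$. For $b\in V$, the element $[b]=\exp(b)$ makes sense in $\widehat R$.

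The next lemma is a $p$-adic analogue of Livšic's theorem that a cocycle is determined by its periodic data.

**Lemma 6.4.** *We have $F\in[b]\Lambda^\times$ for some $b\in V$.*

*Proof.* Let $\Sigma'=\{\chi:\chi^p\in\Sigma\}$, a finite set containing $\Sigma$. In the Galois image in $\operatorname{GL}(A)$, choose a homothety $\gamma\in1+2p\mathbb Z_p$, with $\gamma\ne1$, that fixes $\Sigma'$ pointwise.

Write $\gamma\nu=w\nu$. Then $w=F/\gamma F$ is a unit of $R$ with $w(1)=1$, so $w\in\Lambda^\times$.

Let $\chi\notin\Sigma$ be torsion, with $\gamma$-orbit of length $q$. By Lemma 6.1, $\nu(\chi)\ne0$. The product of the values of $w$ along the orbit is the eigenvalue of $\gamma^q$ on the line spanned by $\nu(\chi)$. By (H), a power of $\gamma^q$ lifts to an element acting trivially on $\operatorname{Hom}(P_\chi,Q_\chi)$. So this product is a root of unity.

Let $\Phi$ be the Frobenius lift $[x]\mapsto[px]$, and put
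$$\lambda=\tfrac1p\log\big(w^p/\Phi w\big)\in\Lambda .$$
Then $\lambda(\chi)=\log w(\chi)-\frac1p\log w(\chi^p)$. So $\lambda$ sums to zero along every orbit of torsion characters outside $\Sigma'$.

View $\lambda$ as a measure on $A$. For a $\gamma$-stable compact open set $S\subset A$, Fourier expansion of its indicator function gives
$$\lambda(S)=\int_S\phi\,d\mathrm{Haar},\qquad\phi=\sum_{\chi\in\Sigma'}\lambda(\chi)\chi^{-1}.$$
Take for $S$ the orbit of a ball $x+p^jA$, with $j$ large. Then $\phi$ is constant on $S$, and $S$ has Haar measure $p^{-j'}$ with $j'\ge j(d-1)$. Since $\lambda$ is $p$-adically bounded, $\phi(x)=0$.

Hence $\lambda(S)=0$ for all $\gamma$-stable $S$. By Pontryagin duality, $\lambda=(1-\gamma)\lambda_1$ for some $\lambda_1\in\Lambda$, and we may take $\lambda_1(1)=0$.

The only $\gamma$-invariant elements of $\widehat R$ are the constants. Therefore
$$F^p/\Phi F=\exp(p\lambda_1)\in1+p\Lambda .$$
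Dividing $F$ by a suitable $[b]$ removes its linear term and does not change this ratio.

Dwork's induction now applies. Suppose the terms of $F$ of degree less than $j$ in the variables $T_i$ are integral, with $j\ge2$. The displayed relation shows that $(p-p^j)F_j$ has coefficients in $p\mathbb Z_p$, where $F_j$ is the part of degree $j$. So $F_j$ is integral. ∎

### 6.4. Conclusion

Enlarge $A$ to contain the element $b$ of Lemma 6.4. Then $u$ restricts to a map
$$u=\sum_{b\in A/A_Y}[b]\,u_b:\ M_X\longrightarrow M_Y\otimes_{\Lambda_Y}R=\bigoplus_{b\in A/A_Y}[b]\,M_Y[1/p],$$
where we have fixed coset representatives.

Enlarge $k$ so that $G_k$ acts trivially on $A/A_Y$ and all $c_\sigma$ lie in $A_Y$. Put $B=A_X\cap a^{-1}(A_Y)$. Each $u_b$ is equivariant for the open homomorphism
$$\alpha_b:B\rtimes G_k\to\Pi_Y^{(1)}=A_Y\rtimes G_k,\qquad(x,\sigma)\mapsto(ax+c_\sigma+\sigma b-b,\ \sigma).$$

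By (M3), the space $H^2(B\rtimes G_k,M_Y)[1/p]$ injects into the line $H^2(B,M_Y)[1/p]$. The class $\alpha_b^*\varepsilon_Y$ spans this line, because its commutator pairing $\bigwedge^2B\to\operatorname{gr}^2U_Y$ is nonzero. So
$$u_{b*}\varepsilon_X=t_b\,\alpha_b^*\varepsilon_Y\qquad\text{for some }t_b\in\mathbb Q_p .$$
Since $\varphi$ respects commutators, reduction to $\operatorname{gr}^2$ gives $\sum_b t_b=1$. Choose $b$ with $t_b\ne0$.

Let $q:X'\to X$ be the cover defined by $B\rtimes G_k\subset\Pi_X^{(1)}$. The class $\varepsilon_X$ vanishes on $\Pi_{X'}$, so $\alpha_b^*\varepsilon_Y$ is torsion there.

Apply Proposition 4.1 at a place above $p$. It gives a morphism $f':X'\to Y$ with $f'_*=a\circ q_*$. By Lemma 2.1, $f'$ is defined over $k$ and is invariant under the geometric deck group of $q$. So it descends to $f:X\to Y$ with $f_*=a$. This proves Theorem B. ∎

## 7. Proof of Theorem C

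Finitely generated fields are sub-$p$-adic. By Theorem A, we may assume that both curves have one cusp. They then have the same genus $g$.

### 7.1. Genus one

Suppose $m\geq3$. The maximal abelian covers of exponent $p$ of $X_{\bar k}$ and $Y_{\bar k}$ have $p^2$ cusps. Their metabelian groups are subquotients of $\Delta_X^{(3)}$ and $\Delta_Y^{(3)}$. Theorem A, over a finite extension, gives an isomorphism between these covers. By uniqueness it commutes with the deck and Galois actions. So it descends to $X\cong Y$.

The failure for $m=2$ rests on a fact about once-punctured elliptic curves due to Chen and Deligne [CD], which we recall. Let $D$ be the profinite metabelian geometric fundamental group of such a curve, with abelianization $T\cong\widehat{\mathbb Z}^2$. Its commutator subgroup is free of rank one over $\widehat{\mathbb Z}[[T]]$, generated by an inertia element. Also $H^1(T,\widehat{\mathbb Z}[[T]])=0$.

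Hence the group of outer automorphisms preserving inertia up to conjugacy injects into $\operatorname{GL}(T)$. This map is also surjective. Indeed, mapping classes give a dense subgroup of $\operatorname{SL}(T)$, and the Galois action for a curve over $\mathbb Q$ gives all determinants. Since $D$ is centre-free [Y1], the arithmetic metabelian group is determined by the Galois module $T$.

Now take an elliptic curve $E$ with complex multiplication by $\mathbb Z[\sqrt{-5}]$, over a number field where its endomorphisms are defined. Let $\mathfrak b$ be a nonprincipal ideal, and put $E'=E/E[\mathfrak b]$. The ideal $\mathfrak b$ is locally principal, so $E$ and $E'$ have isomorphic adelic Tate modules. But $E-\{0\}\not\cong E'-\{0\}$.

### 7.2. Genus at least two

**Lemma 7.1.** *Let $Z$ be a proper curve of genus $g\ge2$ over an algebraically closed field. Let $Z_n\to Z$ be its maximal abelian étale cover of exponent $p^n$. Let $x\ne y$ be points of $Z$, with lifts $x_n,y_n$. Then $x_n-y_n$ is not torsion in $\operatorname{Pic}Z_n$ for large $n$.*

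*Proof.* By specialization, we may assume that $Z,x,y$ are defined over a number field $k$. Fix $k$-rational local parameters $s$ and $t$ at $x$ and $y$.

Suppose $\operatorname{div}\theta=N(x_n-y_n)$. Let the leading terms of $\theta$ at $x_n$ and $y_n$ be $as^N$ and $bt^{-N}$. For each place $v$, put
$$u=\tfrac1N\log|\theta|_v,\qquad\rho_v=\tfrac1N\log|b/a|_v .$$
Outside a fixed finite set of places of $k$, good reduction of the cover gives $\rho_v=0$. We show that the remaining $\rho_v$ are bounded above independently of $n$, and tend to $-\infty$ for $v\mid p$. For large $n$ this contradicts the product formula.

*Archimedean places.* Fix small coordinate discs of radius $r_0$ about $x$ and $y$. The mean values of $u$ on the lifted circles about $y_n$ and $x_n$ differ by $\delta=\rho_v+2\log(1/r_0)$.

By Green's formula, the Dirichlet energy of $u$ outside the $\epsilon$-discs about $x_n$ and $y_n$ is $2\pi(\rho_v+2\log(1/\epsilon))+o(1)$. Each of the two annuli between radii $\epsilon$ and $r_0$ contributes at least $2\pi\log(r_0/\epsilon)$. So the energy $\mathcal E$ outside all the lifted discs is at most $2\pi\delta$.

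The means of $u$ on the circles over $x$ define a function on the grid $(\mathbb Z/p^n)^{2g}$. Apply the Poincaré inequality on translates of a fixed compact piece of the surface. It shows that this function has discrete energy $O(\mathcal E)$, and that one of its values is within $O(\mathcal E^{1/2})$ of the mean about $y_n$.

Effective resistances in a discrete torus of dimension at least $3$ are bounded independently of its size [LPW, Chapter 10]. Hence $\delta^2=O(\mathcal E)=O(\delta)$, and $\delta$ is bounded.

*Finite places.* Work on Berkovich curves over $\mathbb C_v$. The function $u$ is the potential of a unit current, so its slopes have absolute value at most $1$. Lifting a segment to $Z_n$ divides its length by the local degree.

Let $\xi_r$ and $\eta_r$ be the Gauss points of the discs of radius $r$ about $x$ and $y$. For very small $r$, their lifts $\tilde\xi_r,\tilde\eta_r$ near $x_n,y_n$ satisfy
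$$\rho_v+2\log(1/r)\le\operatorname{dist}(\tilde\xi_r,\tilde\eta_r). \tag{7.1}$$

We claim that, for a fixed small $r_0$, the fibre over $\xi_{r_0}$ has bounded diameter. A cover that splits at every type 2 point is topological. So the kernel of $A_Z\to H_1(Z^{\rm an},\mathbb Z_p)$ is the sum of the decomposition groups at finitely many type 2 points. Its elements therefore move points of the fibre a bounded distance.

Over an edge on a cycle of the skeleton, the local degree is at least $p^n$. Indeed, the residue map from $H^1(Z,\mu_{p^n})$ onto the cycles of the skeleton modulo $p^n$ gives a Kummer cover of slope $1$ on that edge. So a path going fewer than $p^n$ times around a fixed cycle lifts to a path of bounded length. This proves the claim.

Lift the segments $[\xi_r,\xi_{r_0}]$ and $[\eta_r,\eta_{r_0}]$, together with a fixed path from $\eta_{r_0}$ to $\xi_{r_0}$. By (7.1) and the claim, $\rho_v=O(1)$ as an upper bound.

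Finally let $v\mid p$, and fix $r_1<r_0$. The covers $Z_n$ cannot all split over the disc of radius $r_1$ about $x$. Otherwise $z-x$ would be infinitely $p$-divisible in $J_Z(k_v)$ for the infinitely many $k_v$-points $z$ of that disc.

An étale cover that splits at $\xi_r$ splits over the whole disc, by gluing to a trivial cover of the rest of $\mathbb P^1$. So, for large $n$, the local degree along $[\xi_{r_1},\xi_{r_0}]$ is at least $p$. This lowers the bound on $\rho_v$ by $(1-1/p)\log(r_0/r_1)$. Since $r_1$ is arbitrary, $\rho_v\to-\infty$. ∎

Now let $\alpha:\Pi_X^{(2)}\cong\Pi_Y^{(2)}$. Apply Theorem A with target $\bar Y$. Since the genera agree, we may identify $\bar X=\bar Y=Z$ so that $\alpha$ is the identity on $A_Z$. Write $X=Z-\{x\}$ and $Y=Z-\{y\}$.

The kernel $C_x$ of $\Pi_X^{(2)}\to\Pi_Z^{(2)}$ is the module of $\mathbb Z_p(1)$-valued measures on the fibre of $\varprojlim Z_n$ over $x$. It is the limit of the weight $-2$ parts of the homology of the abelian covers. So $\alpha(C_x)=C_y$. By Theorem A(2), after conjugation $\alpha$ induces the identity of $\Pi_Z^{(2)}$.

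Fix a point $x_\infty$ over $x$, with stabilizer $D\cong G_k$ in $\Pi_Z^{(1)}$. The image of its Dirac measure is a nonzero $D$-invariant $\mathbb Z_p$-valued measure on the fibre over $y$.

Such a measure is supported on the finite orbits. To see this, take a compact open set containing no point of finite orbit. It is stable under an open subgroup of $D$ acting through a pro-$p$ group. By compactness, the orbits of sufficiently small balls in it have sizes divisible by any given power of $p$. So it has measure zero.

Open subgroups of $D$ have no invariants in $A_Z$, so at most one point has finite orbit. Hence $\alpha(\delta_{x_\infty})=\lambda\delta_{y_\infty}$ for some $\lambda\in\mathbb Z_p$ and some $D$-fixed point $y_\infty$.

Let $Z_n/k$ be the cover defined by $D\cdot p^nA_Z$. The images $x_n,y_n$ of $x_\infty,y_\infty$ are $k$-rational. Pull the extension $\Pi_X^{(2)}$ back to $\Pi_{Z_n}$, and push it out along the map $C_x\to\mathbb Z_p(1)$ that takes the mass over $x_n$.

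The result is the cuspidally central quotient of $\Pi_{Z_n-\{x_n\}}$. Up to a universal sign, its class is $c_1(\mathcal O(x_n))\in H^2(Z_n,\mathbb Z_p(1))$. The same holds for $y$. Therefore
$$\lambda\, c_1(\mathcal O(x_n))=c_1(\mathcal O(y_n)).$$
Comparing degrees gives $\lambda=1$. So $x_n-y_n$ is infinitely $p$-divisible in the finitely generated group $\operatorname{Pic}Z_n$, and hence is torsion. This holds for every $n$, so $x=y$ by Lemma 7.1. This proves Theorem C. ∎
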